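\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bt}{\mathbf t}
\newcommand{\ba}{\mathbf a}
\newcommand{\con}{\mathrm{con}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\mathbf R\!\operatorname{Hom}}
\newcommand{\pair}[2]{\langle #1\,|\,#2\rangle}
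\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\title{GW/PT-correspondence for CY $4$-folds: Descendents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{flushright}
\small\emph{The case of descendent insertions is\\ conspicuously missing from this discussion.}\\
J.~Pardon,~\cite{Pardon}
\end{flushright}

\begin{abstract}
Let $X$ be a smooth projective fourfold with trivial canonical bundle and $b_1(X)=0$. We compute the Pandharipande--Thomas invariants of $X$ with \emph{arbitrary descendent insertions}, in all curve classes. The answer is a closed residue formula in the genus $0$ and genus $1$ Gopakumar--Vafa invariants of Klemm and Pandharipande.

For primary insertions this is the recent theorem of Karpov and Thimm, which we use. To reach descendents, we extend Pardon's method to cycles with marked points, using Karpov's virtual classes for complex-analytic families. The problem reduces to two explicit fourfolds, where it is solved by wall-crossing.

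As an application, we prove the product formula for tautological stable pair invariants conjectured by Cao and Toda.
\end{abstract}

\section{Introduction}

\subsection{Descendents in curve counting}

\subsubsection{}
The K\"unneth components of the Chern character of a universal sheaf are cohomology classes on the moduli space. For sheaves supported on curves, the first non-zero Chern character gives the \emph{primary} classes, which record only the underlying cycle. The others are the \emph{descendents}. Integrals of tautological bundles are descendent integrals, and so, by Riemann--Roch, are the corresponding $K$-theoretic invariants. A sheaf counting theory is therefore not solved until its descendents are known.

For threefolds, a correspondence with Gromov--Witten theory including descendents was predicted in \cite{MNOP2}, and was proved for toric varieties in \cite{PP}. Pardon's proof of the MNOP conjecture \cite{Pardon} concerns primary insertions, and he asks there how descendents might be reached.

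\subsubsection{}
On a Calabi--Yau fourfold, stable pairs have virtual classes by \cite{BJ,OT}. Cao, Maulik and Toda \cite{CMT} conjectured that their primary invariants are given by the Gopakumar--Vafa invariants of \cite{KP}. Karpov and Thimm \cite{KT} have just proved this, building on Karpov's orientations and analytic virtual classes \cite{K1,K2}.

Primary insertions see little of the virtual class. The space $P_n(X,\beta)$ has virtual dimension $n$, and for $n\ge2$ its primary invariants are expected to be mere products of those with $n\le 1$. Beyond them, Cao and Toda have made two conjectures, checked in examples: one on a single descendent of one-dimensional stable sheaves \cite{CT2}, and one on Euler classes of tautological complexes \cite{CT3}. We are not aware of a general formula, even a conjectural one. This paper gives such a formula and proves it.

\subsubsection{}
The method of \cite{Pardon,KT} applies to insertions pulled back from the space of cycles, and descendents are not of this kind. For example, the stable pairs on a rigid elliptic curve $E$ form the spaces $\operatorname{Sym}^nE$. These are contracted to a point in the space of cycles, but they have non-zero descendent invariants for every $n$.

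We therefore work with cycles carrying marked points. We show that the logarithm of the stable pair theory lives on \emph{connected} marked cycles. After a perturbation, it is then determined by characteristic classes of three kinds of curves: smooth rational, nodal rational and elliptic. These classes are universal, so they can be read off from two fourfolds.

\subsection{Main statements}

\subsubsection{The invariants}
Let $X$ be a smooth complex projective fourfold with trivial canonical bundle, and put $c_2=c_2(T_X)$. Let $P_n(X,\beta)$ be the space of stable pairs $\cO_X\to F$ with $[F]=\beta$ and $\chi(F)=n$, with its canonical orientation (\S\ref{ss:families}). If $\FF$ is the universal sheaf and $p$ the projection to $P_n(X,\beta)$, put
\[
 \tau_k(\gamma)=p_*\bigl(\ch_{k+3}(\FF)\cup\gamma\bigr),\qquad \gamma\in H^*(X,\QQ),\ k\ge0 .
\]
Let $\bt(z)=\sum_k\gamma_kz^k/k!$, where the $\gamma_k$ are general cohomology classes with formal coefficients. Coefficients of odd classes are odd. Write $\bt_j(z)$ for the component in $H^j(X)$, and put
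\[
 \tau(\bt)=\sum_k\tau_k(\gamma_k),\qquad
 Z(\bt)=\sum_{n,\beta}q^nQ^\beta\int_{[P_n(X,\beta)]^{\vir}}e^{\tau(\bt)} .
\]

On the Gromov--Witten side we use the invariants of \cite{KP}, recalled in \S\ref{ss:gv}. They are $n_{0,\beta}(\gamma)$ for $\gamma\in H^4$, $n_{0,\beta}(\gamma,\gamma')$ for $\gamma,\gamma'\in H^3$, the genus one invariants $n_{1,\beta}$, and the meeting numbers $m_{\beta_1,\beta_2}$. We also use the linear form $\psi_\beta$ on $H^2(X)$ defined by
\begin{equation}\label{e:psi}
 (D\cdot\beta)\,\psi_\beta(D)=-n_{0,\beta}(D^2)+\frac12\sum_{\beta_1+\beta_2=\beta}(D\cdot\beta_1)(D\cdot\beta_2)\,m_{\beta_1,\beta_2}.
\end{equation}
The existence of such a form is part of the theorem below.

\subsubsection{The formula}
Put
\[
 u=\bt_0'(z),\qquad x=-\frac{q\,e^{u}}z,\qquad y^\beta=Q^\beta\exp\int_\beta\bt_2(z),
\]
\[
 \ell_n(y)=\log(1-x^ny),\qquad \ell(y)=\sum_{n\ge1}\ell_n(y).
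\]
Everything is expanded in $q$ and $Q$. The symbol $\oint$ takes the coefficient of $dz/z$. For Laurent series $f=\sum f_kz^k$ and $g=\sum g_kz^k$, put
\[
 \pair fg=\sum_{k\ge1}k\,f_k\,g_{-k},\qquad\text{so that}\qquad \pair fg-\pair gf=\oint g\,df .
\]
We define three universal series. Below, $n,n',k\ge1$ and $y_3=y_1y_2$.
\begin{align*}
 \mathsf G(y)&=\sum_{n>n'}\pair{\ell_n(y)}{\ell_{n'}(y)}+\frac12\sum_n\pair{\ell_n(y)}{\ell_n(y)},\\
 \mathsf E(y)&=\oint\sum_{k}k\,\frac{\log(1-y^k)}{1-x^k}\,\frac{dx}x,\\
 \mathsf N(y_1,y_2)&=\sum_n\frac{n-1}4\oint\ell_n(y_3)\,d\log\frac{y_1}{x^ny_2}
   +2\mathsf G(y_3)+\pair{\ell(y_1)}{\ell(y_2)-\ell(y_3)}\\
 &\qquad-\sum_{n\ge n'}\pair{\ell_n(y_2)}{\ell_{n'}(y_3)}-\sum_{n>n'}\pair{\ell_n(y_3)}{\ell_{n'}(y_2)} .
\end{align*}
The series $\mathsf N$ is symmetric, although this is not visible (Proposition~\ref{p:X1}).

\begin{thm}\label{t:main}
Let $X$ be a smooth projective fourfold with trivial canonical bundle. Suppose that $\bt_1=0$, which is automatic if $b_1(X)=0$. Then
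\begin{multline*}
 \log Z(\bt)=\sum_{\beta>0}\Bigl(\mathsf R_\beta-n_{0,\beta}(c_2)\,\mathsf G(y^\beta)+n_{1,\beta}\,\mathsf E(y^\beta)\Bigr)\\
 +\frac12\sum_{\beta_1,\beta_2>0}m_{\beta_1,\beta_2}\,\mathsf N(y^{\beta_1},y^{\beta_2}),
\end{multline*}
where
\begin{multline*}
 \mathsf R_\beta=\sum_{n\ge1}\oint\Bigl[\ell_n(y^\beta)\Bigl(n_{0,\beta}\bigl(\bt_4-\tfrac{u'}{12}c_2\bigr)-\tfrac n2\,\psi_\beta(\bt_2')\Bigr)\\
 -\frac12\,\frac{x^ny^\beta}{1-x^ny^\beta}\,n_{0,\beta}(\bt_3,\bt_3)\Bigr]dz .
\end{multline*}
\end{thm}

\subsubsection{Consequences}
The following is immediate.

\begin{cor}
If $b_1(X)=0$, all descendent stable pair invariants of $X$ are determined by its cohomology ring, its class $c_2$, and its primary Gromov--Witten invariants of genus $0$ and $1$. In particular, they are symplectic invariants. Any invariant containing an insertion $\tau_k(\gamma)$ with $\deg\gamma\ge5$ vanishes.
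\end{cor}

Let $M(Q)=\prod_{k\ge1}(1-Q^k)^{-k}$ be the MacMahon function. The simplest new case of the theorem is that, for $\gamma\in H^4(X)$ and $n\ge 1$,
\[
 \sum_\beta Q^\beta\int_{[P_n(X,\beta)]^{\vir}}\tau_{n-1}(\gamma)
 =\frac{(-1)^{n-1}}{(n-1)!}\prod_{\beta>0}M(Q^\beta)^{n_{1,\beta}}\sum_{\beta>0}\sum_{k\mid n}\frac{n_{0,\beta}(\gamma)}k\,Q^{k\beta}.
\]

For a line bundle $L$, put $L^{[n]}=\mathbf Rp_*(\FF\otimes L)$. Call $\beta$ \emph{$L$-trivial} if $L$ has degree zero on every component of every effective cycle of class $\beta$.

\begin{cor}[proved in Section~\ref{s:taut}]\label{c:taut}
Let $\omega$ be an ample class. With all sums and products restricted to $L$-trivial classes,
\[
 \sum_{n,\beta}q^nQ^\beta\int_{[P_n(X,\beta)]^{\vir}}c_n(L^{[n]})
 =\prod_{\beta>0}M(Q^\beta)^{n_{1,\beta}}\prod_{n\ge1}\bigl(1-(-q)^nQ^\beta\bigr)^{n\,e_\beta},
\]
where $e_\beta=n_{0,\beta}(\omega\, c_1(L))/(\omega\cdot\beta)$. If $L=\cO(D)$ for a smooth divisor $D$, then $e_\beta$ is the genus zero Gopakumar--Vafa invariant of $D$, summed over the classes mapping to $\beta$.
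\end{cor}

This is the conjecture of \cite{CT3} for Pandharipande--Thomas stability.

\subsection{What is taken from elsewhere}
We import three recent results, stated in Section~\ref{s:back}: virtual classes in analytic families \cite{K1,K2}, the primary correspondence \cite{KT}, and the wall-crossing theorem of Bojko, Kuhn, Liu and Thimm \cite{BKLT}. The last is applied only to two explicit fourfolds.

Colimits over families, the graph trick and deformation by regluing are ideas of Pardon \cite{Pardon}. Their use in dimension four, together with logarithms of enumeration theories, is due to Karpov and Thimm, who found generators for cycles without marked points. Sections \ref{s:con}--\ref{s:trans} follow their strategy, but give separate proofs, since we need marked points. The list of generic curves is the ``ideal geometry'' of \cite{KP}, and the expression \eqref{e:psi} appears in \cite{CT2}. Computing descendents from Joyce's wall-crossing formula goes back, for points on fourfolds, to Bojko \cite{Bojko}.

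\section{Background material}\label{s:back}

All homology and cohomology groups have rational coefficients unless others are indicated.

\subsection{Families and cycles}
A \emph{family} is a holomorphic submersion $Y\to B$ of relative dimension four between Hausdorff second countable complex manifolds, with a nowhere vanishing relative holomorphic volume form $\Omega$. It need not be proper or surjective. Open embeddings of families are required to preserve $\Omega$.

Let $\cZ(Y)$ be the Barlet space of compact effective $1$-cycles in the fibres \cite{BM}. For a finite set $I$, let $\cZ^I(Y)$ be the space of cycles together with a map from $I$ to the support. Non-zero cycles with connected support form closed analytic subsets $\cZ_\con(Y)$ and $\cZ^I_\con(Y)$. Addition of cycles is a finite map. The total multiplicity $\sum m_i$ of a cycle $\sum m_iC_i$ is upper semicontinuous.

For a space $W$ over $B$, put $H_k(W/B)=H^{\mathrm{BM}}_{k+2\dim B}(W)$. This is the dual of $H_c^{k+2\dim B}(W)$. Such classes can be pulled back along holomorphic maps $B'\to B$, restricted to open sets, pushed forward along proper maps, and multiplied over $B$.

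\subsection{Stable pairs in families}\label{ss:families}
Let $P_n(Y)$ be the space of stable pairs with compact support in the fibres of $Y\to B$, and with $\chi=n$.

\begin{thm}[{\cite[Proposition~10.1, Corollary~11.4]{K2}}]\label{t:vfc}
The space $P_n(Y)$ has a canonical orientation and a class $[P_n(Y)]^{\vir}\in H_{2n}(P_n(Y)/B)$. Both are compatible with holomorphic base change and with open embeddings of families.
\end{thm}

As in \cite[\S3]{KT}, we use the following properties. The map $P_n(Y)\to\cZ(Y)$ is proper, and $n$ is locally bounded below on $\cZ(Y)$. The orientations and classes are multiplicative for disjoint unions $Y_1\amalg Y_2\to B$. For a projective fourfold the class is that of \cite{BJ}, and hence that of \cite{OT}, by \cite{OT2}.

The orientations may be multiplied by $(-1)^n$ without affecting these properties. We fix this sign by requiring that $P_1$ have its complex orientation near $\cO_C$, for $C\cong\PP^1$ with normal bundle $\cO\oplus\cO(-1)^2$. By Lemma~\ref{l:char}(i), this condition does not depend on $C$.

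\subsection{Gopakumar--Vafa invariants}\label{ss:gv}
Write $\sigma_j(d)=\sum_{k\mid d}k^j$. Following \cite{KP}, define $n_{0,\beta}$ and $n_{1,\beta}$ from the connected Gromov--Witten invariants by
\begin{align*}
 \sum_\beta\mathrm{GW}_{0,\beta}(\gamma_1,\dots,\gamma_r)Q^\beta&=\sum_{\beta,d}d^{\,r-3}n_{0,\beta}(\gamma_1,\dots,\gamma_r)Q^{d\beta},\\
 \sum_\beta\mathrm{GW}_{1,\beta}Q^\beta&=\sum_{\beta,d}\frac{\sigma_1(d)}dn_{1,\beta}Q^{d\beta}
 +\frac1{24}\sum_\beta n_{0,\beta}(c_2)\log(1-Q^\beta)\\
 &\qquad-\frac1{24}\sum_{\beta_1,\beta_2}m_{\beta_1,\beta_2}\log(1-Q^{\beta_1+\beta_2}).
\end{align*}
Regard $n_{0,\beta}$ as an element of $H_4(X)$. The meeting numbers vanish unless both classes are non-zero and effective. Otherwise they are given recursively by
\begin{equation}\label{e:meet}
\begin{aligned}
 m_{\beta_1,\beta_2}&=n_{0,\beta_1}\cdot n_{0,\beta_2}+m_{\beta_1,\beta_2-\beta_1}+m_{\beta_1-\beta_2,\beta_2}\qquad(\beta_1\ne\beta_2),\\
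 m_{\beta,\beta}&=n_{0,\beta}\cdot n_{0,\beta}+n_{0,\beta}(c_2)-\sum_{\beta_1+\beta_2=\beta}m_{\beta_1,\beta_2}.
\end{aligned}
\end{equation}

\begin{thm}[{\cite[\S\S1.1, 9.2]{KT}}]\label{t:KT}
The coefficient of $q^0$ in $Z(0)$ is $Z_0=\prod_\beta M(Q^\beta)^{n_{1,\beta}}$. For one class of degree $4$, or two classes of degree $3$,
\[
 \sum_\beta Q^\beta\int_{[P_1(X,\beta)]^{\vir}}\prod_i\tau_0(\gamma_i)=Z_0\sum_\beta n_{0,\beta}(\gamma_\bullet)Q^\beta .
\]
\end{thm}

\subsection{Wall-crossing}\label{ss:wc}
In this subsection $X$ is projective, and we assume that
\begin{equation}\label{e:JU}
 \int_Xa\cup\operatorname{Sq}^2a=0\pmod 2\qquad\text{for all }a\in H^3(X,\ZZ).
\end{equation}

\subsubsection{Orientations}
Under \eqref{e:JU}, the moduli stack of perfect complexes has orientations coming from topological $K$-theory. There are two for each class in $K^0(X)$, and they can be multiplied under direct sums \cite{JU}. The canonical orientation of a space of stable pairs is the restriction of such an orientation \cite[Theorem~1.3]{K1}.

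Let $\Lambda\subset K^0(X)$ be a free subgroup generated by sheaves of dimension at most one. Choose an orientation for each $\alpha\in\Lambda$. Their failure to be compatible with direct sums is a $2$-cocycle. It is symmetric, because the Euler form vanishes on $\Lambda$, and so it is a coboundary. Hence there are \emph{additive} systems of orientations on $\Lambda$, and any two differ by a character $\Lambda\to\{\pm1\}$.

A maximal isotropic subcomplex of $\RHom(F,F)$ defines an orientation at $F$. Replacing one of its basis vectors by the dual vector reverses this orientation. Suppose that a moduli space of stable sheaves is smooth and that $O\subset\Ext^2$ is a maximal isotropic subbundle. Our convention is that $\Ext^0\oplus\Ext^1\oplus O$ gives the virtual class $e(O)$. When $\Ext^2=0$ we call this the \emph{complex} orientation.

We orient a pair $\cO\to F$ using the orientation of $F$ and the isotropic complex $\mathbf R\Gamma(F)$. Thus the complex orientation of a family of sheaves with $H^1(F)=0$ gives the complex orientation of the bundle of spaces $\PP H^0(F)$.

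\subsubsection{The formula}
Fix an ample class $\omega$ and put $\mu(n,\beta)=n/(\omega\cdot\beta)$. A pair $s:\cO\to F$, with $F$ pure of dimension one, is \emph{$t$-semistable} if $\mu(F')\le t$ for all $0\ne F'\subseteq F$, and $\mu(F/F')\ge t$ for all $F'\subsetneq F$ containing the image of $s$. For generic $t$ these pairs form projective schemes, which are open in the stack of complexes with trivial determinant \cite{CT1}. For $t\gg0$ they are the stable pairs. Define $Z^t(\bt)$ in the same way as $Z(\bt)$. For a $K$-theory class $W$ put $e_z(W)=\sum_ic_i(W)z^{\operatorname{rk}W-i}$.

The following is the theorem of \cite[\S\S1.2.1, 1.2.3]{BKLT}, conjectured in \cite{GJT}, with the Lie bracket written out.

\begin{thm}\label{t:wc}
Fix an additive system of orientations. For $\alpha=(n,\beta)$ there is a class $\mathsf z_\alpha$ in the second homology of the stack of semistable sheaves of class $\alpha$. It is defined modulo the action of $B\mathbb G_m$ and has the following properties.
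\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If there are no strictly semistable sheaves, it is the virtual class.
\item It is independent of the framing functor used to define it. In particular, it is preserved by an autoequivalence which identifies the semistable sheaves of two slopes, together with their orientations.
\item On the two sides of a wall $t$, we have $Z^{t+}=\exp\bigl(\sum_{\mu(\alpha)=t}L_\alpha\bigr)Z^{t-}$. Here, for a homology class $\zeta$ on the stack of pairs,
\[
 L_\alpha\int_\zeta e^{\tau(\bt)}=q^nQ^\beta\oint dz\int_{\mathsf z_\alpha\times\zeta}
 \frac{e^{\tau(\bt)}\bigl(\FF_1e^z\oplus\FF_2\bigr)}{e_z\bigl(\RHom(\cO-\FF_2,\FF_1)\bigr)} ,
\]
where $\FF_1$ and $\FF_2$ are the universal sheaves on the two factors.
\end{enumerate}
\end{thm}

The sign in (iii) is fixed by our conventions, since for $\FF_2=0$ it must be the integration formula for a projective bundle.

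The theorem of \cite{BKLT} has hypotheses of the kind introduced in \cite{Joyce}, which hold here for the usual reasons. We use the abelian category of pairs $V\otimes\cO\to F$, where the slope is $\mu(F)$ if $V=0$ and is $t$ otherwise. Semistable pairs are bounded, so each class has finitely many walls and decompositions. The framing functors are $V\oplus H^0(F(m))$. The stacks of semistable objects have projective good moduli spaces (see \cite{CT1}), which gives properness of the auxiliary framed spaces. Orientations exist by \eqref{e:JU}.

\section{Connected classes}\label{s:con}

\subsection{Additive theories}

\begin{dfn}
A \emph{theory} assigns to every family $Y\to B$ a class $\Theta(Y)\in H_*(\cZ^I(Y)/B)$, compatibly with base change and open embeddings. A \emph{connected theory} is defined in the same way, using $\cZ^I_\con$. A theory is \emph{additive} if it vanishes on the zero cycle and $\Theta(Y_1\amalg Y_2)$ is the sum of the pushforwards of $\Theta(Y_1)$ and $\Theta(Y_2)$.
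\end{dfn}

Fix $n$, a finite set $I$, and integers $k_i\ge0$ for $i\in I$. Pull $[P_n(Y)]^{\vir}$ back to $P_n(Y)\times_BY^I$, where $Y^I$ is the fibre power over $B$. Cap it with the classes $\ch_{k_i+3}(\FF)$, taken with support on $\operatorname{Supp}\FF$, and push the result to $\cZ^I(Y)$. This gives a theory of even degree.

The collection of all these theories lies in a commutative ring. The product is given by adding cycles, adding the integers $n$, and distributing the marked points between the two factors. Let $\Theta$ be the logarithm of the collection in this ring. The series defining it is locally finite. By multiplicativity, each component of $\Theta$ is additive.

For a projective fourfold, inserting the classes $\gamma_k$ at the marked points and integrating is a ring homomorphism. It sends $\Theta$ to $\log Z(\bt)$.

\subsection{Lifting to connected cycles}

\begin{prop}\label{p:con}
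Every additive theory is the pushforward of a connected theory.
\end{prop}

\begin{proof}
We separate connected from disconnected cycles by the eigenvalues of an Adams operation.

\step1 Fix a holomorphic map $g:B'\to B$ of complex manifolds. Consider the category of families over the spaces $B\times\C^N$, $N\ge0$. A morphism from $Y$ over $B\times\C^N$ to $Y'$ over $B\times\C^{N+M}$ is a non-empty convex open set $D\subseteq\C^M$, together with an open embedding $Y\times D\to Y'$ over $B\times\C^{N+M}$.

Write $\cZ^{\ge k}$ and $\cZ^{=k}$ for the parts of $\cZ^I$ where the support has at least $k$, or exactly $k$, connected components. Restrict throughout to cycles of total multiplicity at most $d$. This condition and the condition ``$\ge k$'' are open. For $\star$ equal to ``$\ge k$'' or ``$=k$'', put
\[
 A^\star(Y)=H_c^{*+2N}\bigl(\cZ^\star(g^*Y)\bigr),\qquad A^\star=\operatorname*{colim}_YA^\star(Y).
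\]
A morphism acts by the product with the generator of $H_c^{2M}(D)$, followed by extension by zero.

We claim that these colimits are filtered, once morphisms inducing the same maps are identified. Two objects map to the disjoint union of their products with affine spaces. Now let $(D,f)$ and $(D',f')$ be morphisms $Y\to Y'$. Let $U_1,\dots,U_4\subset\C$ be thin convex neighbourhoods of the consecutive sides of a square. Glue the families
\[
 Y'\times U_1,\qquad Y\times D\times U_2,\qquad Y\times\C^M\times U_3,\qquad Y\times D'\times U_4
\]
over the four corners, using $f$, the two inclusions, and $f'$. Locally over $\C$, the result $Y''$ is an open subset of $Y'\times\C$ or of $Y\times\C^{M+1}$, so it is Hausdorff. The morphism $Y'\times U_1\to Y''$ equalises the maps induced by $f$ and $f'$, because a class can be moved around the square. This proves the claim. We obtain long exact sequences
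\begin{equation}\label{e:les}
 \cdots\to A^{\ge k+1}\to A^{\ge k}\to A^{=k}\to A^{\ge k+1}[1]\to\cdots .
\end{equation}

\step2 Let $\sigma:\cZ^I(Y\amalg Y)\to\cZ^I(Y)$ be the addition map. It is finite, preserves total multiplicity, and does not increase the number of connected components. Pullback by $\sigma$, followed by extension by zero, defines an endomorphism $\Psi$ of $A^{\ge k}$.

It also defines an endomorphism of $A^{=k}$, compatible with \eqref{e:les}. To describe it, let $W\subset\cZ^{=k}(Y\amalg Y)$ be the open set of cycles whose two parts are disjoint in $Y$. Then $\sigma:W\to\cZ^{=k}(Y)$ is a covering of degree $2^k$. The map $\Psi$ is pullback to $W$, followed by extension by zero.

\step3 We show that $\Psi=2^k$ on $A^{=k}$. Since $\sigma_!\sigma^*=2^k$, it is enough to show that any $\eta\in H_c^*(W)$ has the same image in $A^{=k}$ as $\sigma_!\eta$.

Let $K\subset W$ be a compact support for $\eta$. Choose a continuous map $h:W\to\C^M$ which is injective on $K$. The product of $\eta$ with the generator of $H_c^{2M}(\C^M)$ equals its product with the Thom class of the graph of $h$. It is therefore supported on the graph of $h|_K$.

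The local biholomorphism $(Y\amalg Y)\times\C^M\to Y\times\C^M$ is injective on the compact set
\[
 \{(y,h(z)):z\in K,\ y\in\operatorname{Supp}z\}.
\]
Hence it is injective on a neighbourhood $Y'$ of this set. Our class comes from $A^{=k}(Y')$, and its images under the two open embeddings of $Y'$ are the classes to be compared.

For general $g$ the same argument applies. We choose $h$ on the cycle space over $B$, injective on the image of $K$, so that $Y'$ is defined over $B$.

\step4 The group $A^{\ge d+1}$ is zero. By \eqref{e:les} and descending induction, $\Psi-2$ is invertible on $A^{\ge2}$. Now let $d\to\infty$. Since $\Psi=2$ on $A^{=1}$, the connecting map $A^{=1}\to A^{\ge2}[1]$ vanishes. Thus $A^{\ge1}\to A^{=1}$ is surjective.

Take $g=\mathrm{id}$. An additive theory $\Theta$ is a linear form on $A^{\ge1}$, and additivity gives $\Theta\circ\Psi=2\Theta$. So $\Theta$ vanishes on the image of $A^{\ge2}$ and descends to $A^{=1}$. This defines classes $\Theta^\con(Y)\in H_*(\cZ^I_\con(Y)/B)$, which push forward to $\Theta(Y)$ and are compatible with open embeddings.

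For general $g$, both $g^*\Theta^\con(Y)$ and $\Theta^\con(g^*Y)$ define linear forms on $A^{=1}$. They agree on the image of $A^{\ge1}$, and so they are equal.
\end{proof}

From now on $\Theta^\con$ denotes the lift of the logarithm of the stable pair theory.

\section{Good curves}\label{s:good}

\subsection{Definitions}

\begin{dfn}
Let $C$ be a curve in a fibre of a family, with normal bundle $N$ in that fibre. We call $C$ a \emph{good rational curve} if:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item it is a smooth $\PP^1$, or two smooth $\PP^1$'s meeting in one node;
\item $N^*$ is globally generated and $H^1(N)=0$;
\item in the nodal case, some section of $N$ smooths the node to first order.
\end{enumerate}
A connected cycle is \emph{good} in two cases. The first is that its support is a good rational curve. The second is that it is $mE$, where $E$ is a smooth elliptic curve whose normal bundle is an iterated extension of degree zero line bundles, none of order at most $m$.
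\end{dfn}

A smooth rational curve is good exactly when $N=\cO\oplus\cO(-1)^2$. In both rational cases $\chi(N)=1$. So the good rational curves form an open subset $S$ of the Douady space, smooth of relative dimension one over $B$. The nodal ones form a divisor $\delta$, which is \'etale over $B$. Let $\tilde\delta\to\delta$ be the double cover which orders the components.

The universal curve $\pi:\cC\to S$ is smooth over $B$. Write $K=c_1(\omega_\pi)$ and $\kappa=\pi_*c_2(T_{Y/B})\in H^2(S)$.

\begin{lem}\label{l:good}
Let $C$ be a good rational curve.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The map $\cC\to Y$ is an embedding near $C$. Its normal bundle $\cN$ restricts to $\cO(-1)^2$ if $C$ is smooth, and to $\cO(-1,0)\oplus\cO(0,-1)$ if $C$ is nodal.
\item If $C=C_1\cup C_2$, then $C_1$ and $C_2$ are good. In a fibre of $Y$, the surfaces swept out by their deformations meet transversally at the node. The surfaces swept out by the deformations of $C_1$ and of $C$ meet cleanly along $C_1$, with excess bundle of degree $-1$.
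\end{enumerate}
\end{lem}

\begin{proof}
A non-zero section of $N$ has no zeros, because $N^*$ is globally generated. This gives the embedding, and shows that $\cN|_C=N/\cO$ has no cohomology. A bundle on $C$ is a sum of line bundles, and $\det\cN|_C=\omega_C$. This proves (i).

Conditions (ii) and (iii) of the definition imply $H^1(C,T_{Y/B})=0$. Hence $H^1(N_{C_i})=0$. Since $N_{C_i}\subset N|_{C_i}$ has no positive summand, $C_i$ is good. The Mayer--Vietoris sequence for $T_{Y/B}|_C$ gives transversality at the node.

Finally, there is an exact sequence $0\to\cO(-1)\to N_{C_1}\to\cN|_{C_1}\to0$. The non-zero section of $N_{C_1}$ maps to a nowhere vanishing section of $\cN|_{C_1}=\cO\oplus\cO(-1)$. The quotient $\cO(-1)$ is the excess bundle.
\end{proof}

\begin{lem}\label{l:open}
The good cycles form an open subset $G\subset\cZ_\con(Y)$. It is the disjoint union of the following open sets: the sets $R_m\cong S$ of cycles $mC$; the sets $N_{a,b}\cong\tilde\delta$ of cycles $aC_1+bC_2$ with $a<b$; and the sets $E_m$ of cycles $mE$, which are \'etale over $B$.
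\end{lem}

\begin{proof}
The maps from $S$, from $\tilde\delta$ and from the Douady space of elliptic curves are holomorphic and injective. Their images are therefore analytic germs at each good cycle $z$. It suffices to show that these germs contain every holomorphic arc $\Delta\to\cZ_\con$ through $z$. Let $s$ be the coordinate on $\Delta$, and let $T\subset Y\times\Delta$ be the reduced support of the arc. It is proper and flat over $\Delta$, and its structure sheaf pushes forward to $\cO_\Delta$.

Suppose that $z$ is supported on a good rational curve $C$, with ideal $\mathcal I$ in the total space $Y$. The bundles $\mathcal I^k/\mathcal I^{k+1}$ are globally generated on a curve of genus zero, so their $H^1$ vanishes. Hence $\mathcal I$ is generated by global functions on the formal neighbourhood of $C$. By the theorem on formal functions, these pull back on $T$ to elements of $s\,\C[[s]]$. The scheme-theoretic central fibre of $T$ is thus contained in $C$, and so equals $C$. Therefore $T$ is an arc in $S$. If its general member is smooth, the multiplicities of $z$ are equal. This proves the assertion for $R_m$ and $N_{a,b}$.

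Suppose that $z=mE$. Since $H^*(N)=0$, the curve $E$ deforms uniquely over $\Delta$. Let $\mathcal I$ be the ideal of this deformation, and suppose that some component of $T$ is not contained in it. Apply semistable reduction to that component. We get a surface whose central fibre $T_0$ is connected, nodal and of degree at most $m$ over $E$.

Let $k\ge1$ be maximal such that $\mathcal I$ pulls back into $(s^k)$. Dividing by $s^k$ gives a non-zero section of the pullback of $N$ to $T_0$. So one of the line bundles filtering $N$ has a non-zero section on $T_0$. It has degree zero on every component, so this section has no zeros. Taking a norm, we find that the line bundle has order at most $m$, a contradiction.
\end{proof}

\subsection{An example}

\begin{ex}\label{ex:X1}
Let $X_1\subset\PP^5\times\PP^1\times\PP^1$ be a general complete intersection $f_1=f_2=f_3=0$ of multidegrees $(2,1,0)$, $(2,0,1)$ and $(2,1,1)$. It is smooth, with trivial canonical bundle. Let $H,h_1,h_2$ be the hyperplane classes. Let $\beta_1,\beta_2$ be the classes of the two rulings of $\PP^1\times\PP^1$, with $h_i\cdot\beta_i=1$, and put $\beta_3=\beta_1+\beta_2$.

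The locus $f_1=f_2=0$ is obtained from $\PP^5$ by two blow-ups with simply connected centres, and $X_1$ is an ample divisor in it. Hence $H^3(X_1,\ZZ)=0$, and \eqref{e:JU} holds.

The eight coefficients of the $f_i$ are general quadrics on $\PP^5$. By Bertini's theorem, the positive-dimensional fibres of $X_1\to\PP^5$ are reduced, and the curves in them form three families $\cC_j\to\Sigma_j$ of classes $\beta_j$.
\begin{itemize}
\item The curve $\Sigma_1\subset\PP^5\times\PP^1$ is a smooth complete intersection of two divisors of degree $(2,0)$ and three of degree $(2,1)$. Its canonical class has degree $(4,1)$, so its genus is at least two. All fibres of $\cC_1$ are smooth. The family $\cC_2$ is similar.
\item The curve $\Sigma_3$ is the intersection of the four quadrics which are the coefficients of $f_1$ and $f_2$. The fibres of $\cC_3$ are the conics $f_3=0$. The discriminant is a quartic, and its $64$ simple zeros on $\Sigma_3$ give nodal fibres.
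\end{itemize}
The normal bundle sequence gives $N=\cO\oplus\cO(-1)^2$ for the rulings, and $N=\cO\oplus\cO(-1,0)\oplus\cO(0,-1)$ for the conics. So all these curves are good.

Let $g_j$ be the genus of $\Sigma_j$, and let $\delta_j=0,0,64$ be the number of nodal fibres. We have $\chi(\cN)=0$ and $\det\cN=K_{\cC_j}$. Riemann--Roch on $\cC_j$ and Lemma~\ref{l:good} give
\begin{equation}\label{e:numbers}
\begin{gathered}
 \cC_j^2=2-2g_j,\qquad \kappa_j:=c_2\cdot\cC_j=2g_j-2+2\delta_j,\\
 \cC_1\cdot\cC_2=64,\qquad \cC_1\cdot\cC_3=\cC_2\cdot\cC_3=-64 .
\end{gathered}
\end{equation}
In particular, $\kappa_1\ne0$.
\end{ex}

\subsection{Characteristic classes}
A cohomology class on $S$, $\tilde\delta$ or $E_m$ is \emph{natural} if it is defined for all families, compatibly with base change and open embeddings.

\begin{lem}\label{l:char}
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
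\item A natural locally constant function on $S$, on $S\setminus\delta$, on $\tilde\delta$ or on $E_m$ is a constant, independent of the family.
\item A natural class in $H^2(S)$ is a universal linear combination of $\kappa$ and $[\delta]$. In particular, $\pi_*c_2(\cN)=2[\delta]-\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
For $E_m$, degenerate the fourfold to the normal bundle of $E$, and then split this bundle. The triples of line bundles which occur, on all elliptic curves, form a connected family. This proves (i) for $E_m$. For rational curves we construct a universal example.

\step1 Let $V=\C^4$. Let $\mathbb G\subset\operatorname{Gr}(3,\Lambda^2V)$ be the open set of subspaces $A$ on which the Pl\"ucker quadric has rank at least two. Its complement has codimension three. The subspace $A$ cuts out a conic in $\operatorname{Gr}(2,V)$, and we let $\cN$ be the tautological subbundle on it. The group $GL(V)$ has two orbits on $\mathbb G$, the smaller being the divisor of nodal conics. The bundle $\cN$ has the form described in Lemma~\ref{l:good}(i).

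Put $\Lambda_A=\det A^*\otimes\det V$. By adjunction, the conic has dualising sheaf $\det\cN\otimes\Lambda_A$. Consider triples $(A,A',\xi)$, where $A'$ is a complement to $A$ and
\[
 \xi:\Lambda_A\to\operatorname{Hom}(A,A')=T_A\mathbb G
\]
is linear. If the conic is nodal, we require $\xi$ to be transverse to the nodal divisor. These triples form a manifold $\mathbb B_0$. It is the complement of a subset of codimension two in an affine bundle over $\mathbb G$.

For small $y\in\Lambda_A$, the graphs of $\xi(y)$ give a one-parameter family of conics with smooth total space. The total space of $\cN$ over this surface is a fourfold with a canonical volume form, and the conics are good in it. We obtain a $GL(V)$-equivariant family over $\mathbb B_0$. It descends to
\[
 \mathbb B=\bigl(\mathbb B_0\times\{\text{surjections }\C^{10}\to V\}\bigr)/GL(V).
\]

The group $H^2(\mathbb B)$ is spanned by $c_1(A)$ and $c_1(V)$. The space $\mathbb B$ and its open subset of smooth conics are connected. So is the space of ordered nodal conics, since an element of $GL(V)$ exchanges the two components.

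\step2 Let $Y\to B$ be any family. Classes in $H^0(S)$ and $H^2(S)$ are detected by maps from points and from closed oriented surfaces. Approximating such a map by a real analytic one and complexifying it, we obtain a holomorphic map $T\to S$, where $T$ is Stein of dimension at most two. Base change along $T\to B$. Then $S\to T$ has a section, and it is enough to compute our class along this section. We may shrink $T$ and work near the section.

First degenerate $Y$ to the normal bundle $\cN$ of $\cC$, rescaling $\Omega$. The curves stay good. The bundle $V=(\pi_*\cN^*)^*$ has rank four, and by Lemma~\ref{l:good}(i) it embeds the fibres of $\cC$ as plane sections of $\operatorname{Gr}(2,V)$. Let $A_y\subset\Lambda^2V$ be the corresponding subspaces, for $y\in S$.

Since $T$ is Stein, we can make the following choices \cite{Forst}. Identify $S$, near the section, with a neighbourhood of zero in a line bundle $\Lambda$ on $T$. Identify $V$ with a pullback from $T$, and choose ten generating sections. Choose a complement $A'$ to $A=A_0$. Then $A_y$ is the graph of a map $\xi(y)$ with $\xi(0)=0$. The volume form is given by a nowhere vanishing section $\nu(y)$ of $\Lambda_A\otimes\Lambda^*$.

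Replace $\xi(y)$ by $\xi(\lambda y)/\lambda$, and $\nu(y)$ by $\nu(\lambda y)$, for $|\lambda|<2$. This does not change the first derivative of $\xi$ at $y=0$, so the curves over the section stay good. At $\lambda=0$ the family is pulled back along a holomorphic map $T\to\mathbb B$.

\step3 A natural class is therefore determined by its restriction to the section $y=0$ over $\mathbb B$. This proves (i), and shows that the natural classes in (ii) form a space of dimension at most two. By \eqref{e:numbers}, $\kappa$ and $[\delta]$ are linearly independent. The same numbers give the formula for $\pi_*c_2(\cN)$.
\end{proof}

\section{Reduction to good curves}\label{s:trans}

Let $X$ be a projective fourfold with trivial canonical bundle, and fix $\beta>0$. In this section a connected theory $\Xi$ has degree zero and no marked points. It is defined on families equipped with a continuous map $\rho:Y\to X$, and it may depend on $\rho$. Write $\Xi(X)_\beta\in\QQ$ for its degree on the connected cycles of class $\beta$ in $X$.

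\begin{thm}\label{t:red}
There are a family $Y\to\C^N$, a map $\rho:Y\to X$ with $\rho^*c_2=c_2(T_{Y/\C^N})$, and a class $\vartheta\in H_c^{2N}(G)$, such that
\[
 \Xi(X)_\beta=\langle\Xi(Y)|_G,\vartheta\rangle
\]
for every connected theory $\Xi$. The class $\vartheta$ is supported on cycles of class $\beta$, each of whose components has a non-zero effective class in $X$.
\end{thm}

\begin{proof}
\emph{Step 1.} Let $\mathcal K$ be the compact space of connected cycles of class $\beta$. Choose a topological embedding $g:\mathcal K\to\RR^N\subset\C^N$, and put
\[
 \Gamma=\{(g(z),x):z\in\mathcal K,\ x\in\operatorname{Supp}z\}\subset\C^N\times X .
\]
Then $\Xi(X)_\beta$ is the pairing of $\Xi(\C^N\times X)$ with the Thom class of the graph of $g$. It depends only on a neighbourhood of $\Gamma$.

A general hypersurface $D=\{s=0\}$ of large degree contains no curve of degree at most $\deg\beta$. Fix a Hermitian metric on $\cO(D)$. By compactness, there is $c>0$ such that each of these curves has a point with $|s|>2c$.

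The set $F=\Gamma\cap(\C^N\times D)$ is compact, with finite fibres $F_t$ over $\RR^N$. We claim that it has a Stein neighbourhood $U\subset\{|s|<c\}$. Take a small relatively compact neighbourhood $O$ of $F$. We may assume that for each $t_0\in\RR^N$, the fibres of $\overline O$ with $\operatorname{Re}t$ near $t_0$ lie in one affine open subset of $X$. On this subset, choose a strictly plurisubharmonic function which is negative on $F_{t_0}$ and positive on $(\partial O)_{t_0}$. Both inequalities persist for real $t$ near $t_0$.

Patch these functions by a partition of unity in $\operatorname{Re}t$, and add a large multiple of $|\operatorname{Im}t|^2$. The result is strictly plurisubharmonic on $\overline O$, negative on $F$ and positive on $\partial O$. The subset $U\subset O$ where it is negative is Stein.

\step2 Choose $\epsilon>0$ and a relatively compact neighbourhood $Y_0$ of $\Gamma$ with $\overline{Y_0}\cap\{|s|\le2\epsilon\}\subset U$. Put
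\[
 Y_1=Y_0\cap\{|s|<2\epsilon\},\qquad Y_2=Y_0\cap\{|s|>\epsilon\},\qquad W=U\setminus\{s=0\}.
\]
The manifold $W$ is Stein. Choose Stein Runge subsets $W'\Subset W''\Subset W$ with $\overline{Y_1}\cap\overline{Y_2}\subset W'$.

A relative holomorphic $2$-form $\theta$ defines a volume-preserving vertical vector field $w_\theta$ by $\iota_{w_\theta}\Omega=d\theta$. Choose fields $w_1,w_2,\dots$ of this kind on $W$, bounded by $1$ on a fixed neighbourhood of $\overline{W''}$. We require that their span be dense among all the $w_\theta$, and that each occur infinitely often. For $\ba$ in a small ball of the Banach space $\ell^1$, put
\[
 \phi_\ba=\lim_{j\to\infty}e^{a_jw_j}\circ\cdots\circ e^{a_1w_1}:W''\to W .
\]
This is a volume-preserving embedding, close to the identity and holomorphic in $\ba$.

Form $Y_\ba$ from $Y_1\amalg Y_2$ by identifying $y\in Y_1\cap W''$ with $\phi_\ba(y)$ whenever the latter lies in $Y_2$. For small $\ba$, the identified points lie in a compact subset of $W'$. So the graph of the identification is closed, and $Y_\ba$ is a family. For $\ba=0$ it is $Y_0$.

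The Kodaira--Spencer cocycle of $\partial/\partial a_j$ is the image of $w_j$ under the composite of the later flows. This composite tends to the identity as $j\to\infty$. Hence, at every $\ba$, the closed span of these cocycles contains $w_\theta$ for every $\theta$ on $W'$.

\step3 Call a compact curve $C$ in a fibre of $Y_\ba$ \emph{admissible} if each of its components has a point of $Y_2$ with $|s|>c$. Let $f:\tilde C\to C$ be its normalisation, and let $\Delta$ be an effective divisor on $\tilde C$. Write $T$ for the relative tangent bundle. We show that the classes of fields $w_\theta$ vanishing along $\Delta$ span $H^1(\tilde C,f^*T(-\Delta))$.

Let $C_{12}$ be the part of $C$ lying over $W'$, where points of $Y_1$ are mapped to $W$ by $\phi_\ba$. It is a closed analytic subset of $W'$, because $C$ is compact. Put $C_i=(C\cap Y_i)\cup C_{12}$, so that $C_1\cap C_2=C_{12}$. Neither $C_i$ contains a compact curve: $C_1$ by admissibility, and $C_2$ because $X\setminus D$ is affine. So $H^0(C_{12},\mathcal G)\to H^1(C,\mathcal G)$ is onto for every coherent sheaf $\mathcal G$ on $C$.

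Take $\theta$ vanishing on $C$, and vanishing to high order on $f(\Delta)$. For such $\theta$, the map $\theta\mapsto f^*w_\theta$ is $\cO$-linear. It is surjective at the smooth points of $C$ outside $f(\Delta)$. Its image therefore extends to a subsheaf $\mathcal G\subset f_*(f^*T(-\Delta))$ of finite colength. Cartan's theorem B on $W'$ now proves the assertion.

If $\theta$ vanishes to second order on $C$, then $w_\theta$ vanishes on $C$ and acts on $N_C$ by a traceless endomorphism. At smooth points, all traceless endomorphisms arise in this way. For $C$ smooth or nodal, the same argument shows that these fields span $H^1(C,\mathfrak{sl}(N_C)\otimes I_{\operatorname{Sing}C})$.

\step4 Consider the space of pairs $(\ba,f)$, where $f$ is the normalisation of an admissible curve of a fixed topological type. It is the zero set of a family of Cauchy--Riemann operators, as in \cite[Chapter~3]{MS}. The cokernels in Step 3 are finite-dimensional, so by Step 2 they are already spanned by the variations of $\ba$. We draw three conclusions.
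\begin{itemize}
\item This space is a separable Banach manifold, and it is submersive over the moduli of the domain.
\item Evaluation of $1$-jets at any finite set of distinct points is a submersion.
\item On embedded smooth or one-nodal curves, the map to the stack of pairs $(C,N)$ with $\det N=\omega_C$ is a submersion. In the nodal case we include in these data the map from $N$ to the line of smoothings of the node.
\end{itemize}
By the Sard--Smale theorem, for $\ba$ in a residual set, all loci defined by conditions on these jets and bundles have the expected dimension. We now count.

Maps from $r$ components of genera $g_i$ depend on $N+\sum(1-g_i)$ parameters. A point through which $b\ge2$ branches pass imposes $3b-4\ge2(b-1)$ conditions. So connected curves depend on at most $N+2-r-\sum g_i$ parameters. This is at least $N$ in only three cases: one rational component, two rational components, and one elliptic component.

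In these cases, any further double point, ramification point or tangency lowers the dimension by at least two. On $\PP^1$, the bundles other than $\cO\oplus\cO(-1)^2$ have codimension at least two. In the other two cases the stack of bundles is irreducible, and goodness is a non-empty open condition.

Hence the connected admissible cycles which are not good lie in countably many locally injective images of complex manifolds of dimension at most $N-1$. They form a set of topological dimension at most $2N-2$. It follows that every class in $H_c^{2N}$ of the connected admissible cycles comes from $H_c^{2N}(G)$.

\step5 Choose $\ba$ such that $\ba/j$ lies in the residual set for every $j\ge1$. The $Y_{\lambda\ba}$ form a family over $\C^N\times\{|\lambda|<2\}$. Shrink its total space around $\Gamma$, so that the projection to $X$ extends to a map $\rho$ with $\rho^*c_2=c_2(T)$.

Take a small compact neighbourhood of the graph of $g$ in the space of connected cycles of this family. By compactness of cycles of bounded volume, its members are admissible and their components have effective classes. Extend the function $t-g(z)$ continuously to this neighbourhood. For small $\lambda$ its zero set lies in the interior. It therefore pulls the Thom class of $0\in\C^N$ back to a compactly supported class $\vartheta_\lambda$.

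By compatibility with base change, $\langle\Xi(Y_{\lambda\ba}),\vartheta_\lambda\rangle$ is independent of $\lambda$. Take $\lambda=1/j$ with $j$ large, and apply Step 4.
\end{proof}

\section{Two fourfolds}\label{s:two}

Let $Y_5$ be a general quintic threefold and $E$ an elliptic curve, and put $X_2=Y_5\times E$. Condition \eqref{e:JU} holds for $X_2$ by the K\"unneth formula. We compute $Z(\bt)$ for even $\bt$, on $X_1$ in the classes $a\beta_1+b\beta_2$, and on $X_2$ in the classes $m[E]$.

\subsection{The wall-crossing operators}
In these classes every stable sheaf is scheme-theoretically supported on a fibre of $X_1\to\PP^5$ or of $X_2\to Y_5$. If it has a non-zero section, then it contains the structure sheaf of a reduced subcurve of that fibre. So its slope is positive on $X_1$, and non-negative on $X_2$. This has two consequences. First, $Z^t=1$ for $t<0$. Second, the Harder--Narasimhan slopes of the sheaf in a stable pair are positive on $X_1$, and non-negative on $X_2$.

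Let $v_\alpha=v^{(2)}+v^{(1)}+v^{(0)}$, with $v^{(i)}\in H_{2i}(X)$, be the slant product of $\ch(\FF)$ with $\mathsf z_\alpha$. It is defined modulo multiples of $\alpha$. Put $\chi(v)=v^{(0)}+c_2\cdot v^{(2)}/12$, and
\[
 V(v)=\Bigl(\int_{v^{(2)}}\bigl(\bt_4-\tfrac{u'}{12}c_2\bigr)+\int_{v^{(1)}}\bt_2'\Bigr)dz+\chi(v)\,d\log x,
 \qquad \mathsf x^\alpha=(-x)^ny^\beta .
\]
Note that $\mathsf x^\alpha V(\alpha)=d\mathsf x^\alpha$ has no residue.

\begin{lem}\label{l:gauss}
Let $\varepsilon(\alpha,\alpha')$ be $1$, $\frac12$ or $0$, according as $\mu(\alpha)$ is greater than, equal to or less than $\mu(\alpha')$. Then, summing over classes with $n\ge0$,
\[
 \log Z(\bt)=\sum_\alpha\oint\mathsf x^\alpha V(v_\alpha)
 +\sum_{\alpha,\alpha'}\varepsilon(\alpha,\alpha')\,\bigl(v^{(2)}_\alpha\cdot v^{(2)}_{\alpha'}\bigr)\pair{\mathsf x^\alpha}{\mathsf x^{\alpha'}} .
\]
\end{lem}

\begin{proof}
The class $\mathsf z_\alpha$ has degree two, while $\tau_k(\gamma)$ has degree at least three if $\deg\gamma\ge5$. So the operator $L_\alpha$ does not involve $\bt_j$ for $j\ge5$. By induction on the walls, neither does $Z^t$.

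Twisting $\FF_1$ by $e^z$ turns $e^{\tau(\bt)}$ into the same expression with $\bt$ expanded at $z$. Also $e_z(\mathbf R\Gamma\FF_1)=z^n(1+c_1/z+\cdots)$, and $c_1$ integrates to $\chi(v_\alpha)$ over $\mathsf z_\alpha$. These two factors contribute multiplication by $\oint\mathsf x^\alpha V(v_\alpha)$.

The remaining factor is $e_z(\RHom(\FF_2,\FF_1))$. We expand it by Riemann--Roch. The components of $\ch(\FF_1)$ in $H^{\ge5}(X)$ produce descendents of $\FF_2$ which integrate to zero, as we have just seen. The only other component which survives is $v^{(2)}_\alpha$. It contributes
\[
 \sum_{k\ge0}(k+1)!\,z^{-k-2}\,\tau_k\bigl(v^{(2)}_\alpha\bigr).
\]
This acts by differentiation in the direction $\bt_4(w)=v^{(2)}_\alpha/(z-w)^2$, expanded for $|w|<|z|$.

Thus $L_\alpha$ is the sum of an affine function of $\bt_4$ and a derivative in $\bt_4$ with coefficients independent of $\bt_4$. The derivative in $L_\alpha$, applied to the function in $L_{\alpha'}$, gives $(v^{(2)}_\alpha\cdot v^{(2)}_{\alpha'})\pair{\mathsf x^\alpha}{\mathsf x^{\alpha'}}$. Now apply the exponentials of Theorem~\ref{t:wc} to $1$, in order of increasing slope.
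\end{proof}

We must also match the orientations. For $X_1$, let $\Lambda$ be generated by a point and the two rulings. For $X_2$, let it be generated by a point, by $E$, and by a line $l\subset Y_5$ with normal bundle $\cO(-1)^2$.

Let $\Lambda_+\subset\Lambda$ be the monoid generated by stable pairs on the smooth curves of the corresponding families. By the statement on slopes above, it contains the classes of all stable pairs under consideration. Any two of its elements are represented by stable pairs with disjoint supports. For such pairs, both the canonical orientations and those induced by an additive system are multiplicative. So their ratio is a homomorphism $\Lambda_+\to\{\pm1\}$, and it extends to $\Lambda$. After twisting by this character, we may assume that the additive system induces the canonical orientations.

\subsection{Rational curves}

\begin{prop}\label{p:X1}
The series $\mathsf N$ is symmetric. On $X_1$, with $y_j=y^{\beta_j}$,
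\begin{multline*}
 \log Z(\bt)=\sum_{j=1}^3\sum_{n\ge1}\oint\ell_n(y_j)\Bigl(\int_{\cC_j}\bigl(\bt_4-\tfrac{u'}{12}c_2-\tfrac n2K\bt_2'\bigr)\Bigr)dz\\
 -\sum_{j=1}^3\kappa_j\mathsf G(y_j)+64\,\mathsf N(y_1,y_2).
\end{multline*}
Moreover, near a smooth good rational curve taken with multiplicity one, the canonical orientation of $P_n$ is $(-1)^{n-1}$ times the complex one.
\end{prop}

\begin{proof}
\emph{Step 1.} There are no stable pairs with $n=0$ and $\beta\ne0$, so the wall $t=0$ contributes nothing. Fix a bound on $n$, and choose $\omega$ with $\omega\cdot\beta_2\gg\omega\cdot\beta_1$.

A pure sheaf on a nodal conic is a sum of line bundles on subcurves. It follows that the stable sheaves of positive slope, within our bound, form families $\mathcal L_{n,j}$ over $\Sigma_j$, of class $(n,\beta_j)$, for $n\ge1$. Here $\mathcal L_{n,1}=\cO_{\cC_1}((n-1)h_1)$, and $\mathcal L_{n,j}=\cO_{\cC_j}((n-1)h_2)$ for $j=2,3$. Their slopes are ordered as
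\begin{equation}\label{e:order}
 (1,\beta_3)<(1,\beta_2)<(2,\beta_3)<(2,\beta_2)<\cdots<(1,\beta_1)<(2,\beta_1)<\cdots .
\end{equation}

For two members of one family, $\Ext^1$ is the tangent line of $\Sigma_j$ if they coincide, and is zero otherwise. So $T\mapsto\mathcal L_{n,j}\otimes\pi^*T$ identifies the stack of length $k$ sheaves on $\Sigma_j$ with the stack of semistable sheaves of class $k(n,\beta_j)$. Hence, modulo the class of the fibre,
\[
 v_{k(n,\beta_j)}=c_{k,n,j}\,\ch(\mathcal L_{n,j})\qquad\text{for some }c_{k,n,j}\in\QQ .
\]

\step2 Consider a stable pair of class $k(1,\beta_j)$. Its stable factors have positive slope, so they all lie in the family $\mathcal L_{1,j}$. Therefore $P_k(X_1,k\beta_j)=\operatorname{Sym}^k\Sigma_j$. This is smooth of the expected dimension. It has its complex orientation, by multiplicativity and our normalisation.

Let $h$ be the class of $\operatorname{Sym}^{k-1}\Sigma_j$. For $\gamma\in H^4(X_1)$ we have $\tau_{k-1}(\gamma)=-(\int_{\cC_j}\gamma)(-h)^k/k!$. Comparing with the term of Lemma~\ref{l:gauss} which is linear in $\bt_4$, we get $c_{k,1,j}=(-1)^{k-1}/k$.

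Tensoring by $\cO(h_i)$ changes the additive system by a character, which is trivial on the class of a point. By Theorem~\ref{t:wc}(ii), there are signs $s_j$ with
\[
 c_{k,n,j}=(-1)^{k-1}s_j^{k(n-1)}/k .
\]
The sign $s_j$ compares the canonical and the complex orientation of $P_2$ near a smooth fibre of $\cC_j$. By Lemma~\ref{l:char}(i) it is a universal constant $s$. Thus
\[
 \sum_kc_{k,n,j}\,\mathsf x^{k(n,\beta_j)}=\log\bigl(1-(-s)^{n-1}x^ny_j\bigr).
\]

\step3 Put $\lambda=c_1(\mathcal L_{n,j})-K/2$. Modulo the class of a fibre,
\[
 \lambda=-\frac n2K+\frac{n-1}4\sum(C_1-C_2),
\]
where the sum is over the nodal fibres and $C_i$ has class $\beta_i$. Indeed, the two sides have the same degree on every component of every fibre. Use this representative. We have $K^2=-\delta_j$, so Grothendieck--Riemann--Roch gives
\[
 v^{(2)}=\cC_j,\qquad v^{(1)}=\lambda,\qquad \chi(v)=\frac{\lambda^2}2+\frac{\delta_j}8=-\delta_j\frac{n(n-1)}4 .
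\]
Therefore
\[
 V(\ch\mathcal L_{n,j})=\Bigl(\int_{\cC_j}\bigl(\bt_4-\tfrac{u'}{12}c_2-\tfrac n2K\bt_2'\bigr)\Bigr)dz+\delta_j\frac{n-1}4\,d\log\frac{y_1}{x^ny_2}.
\]
Substitute this in Lemma~\ref{l:gauss}, using \eqref{e:numbers} and \eqref{e:order}. We obtain the stated formula, except that $\ell_n(y)$ is everywhere replaced by $\log(1-(-s)^{n-1}x^ny)$.

\step4 The same calculation applies with $\beta_1$ and $\beta_2$ exchanged, and $Z$ does not depend on $\omega$. So the modified series $\mathsf N$ is symmetric. The part of $\mathsf N(y_1,y_2)-\mathsf N(y_2,y_1)$ of order $q^2Q^{\beta_3}$ is
\[
 \frac s2\oint x^2y_3\,d\log\frac{y_1}{y_2}+\oint xy_2\,d(xy_1)=\frac{1+s}2\oint x^2y_3\,d\log\frac{y_1}{y_2}.
\]
The last residue is not identically zero, so $s=-1$. This proves the formula and the symmetry. The statement on orientations follows from $c_{1,n,j}=(-1)^{n-1}$ and Lemma~\ref{l:char}(i).
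\end{proof}

\subsection{Elliptic curves}
In the classes $m[E]$, the genus zero invariants and the meeting numbers of $X_2$ vanish. Also $n_{1,[E]}$ is the Euler number $e=e(Y_5)=-200$, and $n_{1,m[E]}=0$ for $m>1$ \cite{CMT}.

\begin{prop}\label{p:X2}
Suppose that $\bt_2$ is pulled back from $E$, and that $\bt_4=u'c_2/12$. Then $\log Z(\bt)=e\,\mathsf E(y)$ in these classes, where $y=y^{[E]}$.
\end{prop}

\begin{proof}
\emph{Step 1.} The classes $v^{(2)}_\alpha$ lie in $H_2(Y_5)\otimes[E]$, so their intersection numbers vanish. Let $r(v)$ be the degree of $v^{(1)}$ over $E$. For $\alpha=(n,m[E])$, we have $V(v)=r(v)\,d\log y+\chi(v)\,d\log x$. Lemma~\ref{l:gauss} becomes
\begin{equation}\label{e:ell}
 \log Z=\sum_{n\ge0,\ m\ge1}\frac{I_{n,m}}m\oint(-x)^ny^m\,\frac{dx}x,\qquad I_{n,m}=m\chi(v_\alpha)-n\,r(v_\alpha).
\end{equation}
Since $\log M(Q)=\sum_d\sigma_2(d)Q^d/d$, Theorem~\ref{t:KT} gives $I_{0,d}=-e\,\sigma_2(d)$.

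Let $d=\gcd(n,m)$. A Fourier--Mukai transform along $E$ identifies the semistable sheaves of classes $(0,d[E])$ and $(n,m[E])$. It acts on $(m,n)$ and on $(r(v),\chi(v))$ by the same element of $SL_2(\ZZ)$. By Theorem~\ref{t:wc}(ii), $I_{n,m}=I_{0,d}$ up to the effect of the transform on orientations. It remains to find this sign.

\step2 Consider an open set $Y'\times\Delta$, where $Y'$ is a threefold with a volume form and $\Delta$ is a disc. Pushing sheaves forward to $Y'$ and taking $\RHom$ there gives a maximal isotropic complex. We call the resulting orientation \emph{split} (cf.\ \cite[\S1.2.2]{K1}). It is additive on sheaves of dimension at most one, as one sees on sheaves with disjoint supports. On a skyscraper sheaf it depends only on a hyperplane in the tangent space, and so it is independent of the splitting.

First take $Y'=Y_5$. On $\cO_l(n-1)$, the split orientation differs from the complex one by a sign independent of $n$. Our orientation differs from the complex one by $(-1)^{n-1}$, by Proposition~\ref{p:X1}. So on skyscraper sheaves our orientation is opposite to the split one.

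Next take $Y'=\Delta^2\times E$. Our orientation differs from the split one by a character of the classes $(n,m[E])$. We have just found its value on a point. To find its value on $(0,[E])$, note that the moduli space is $Y_5\times E^\vee$, and that $\Ext^*(F,F)=\Lambda^*T$ for its tangent space $T$. The split orientation is given by $\Lambda^*T'$ for a hyperplane $T'\subset T$. This differs from $\C\oplus T\oplus\Lambda^2T'$ in one basis vector. So the split orientation gives the virtual class $-c_3(\Lambda^2T_{Y_5})=e\,[E^\vee]$.

The Poincar\'e bundle has Euler characteristic $-1$. Hence the split orientation gives $I_{0,1}=-e$, which is the value found in Step 1. So the character is $(-1)^n$.

\step3 Fourier--Mukai transforms along $E$ commute with pushforward to $\Delta^2\times E$, so they preserve the split orientation. The stacks of semistable sheaves are connected. Therefore $I_{n,m}=-(-1)^ne\,\sigma_2(\gcd(n,m))$. The proposition follows from \eqref{e:ell} and the identity
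\[
 -\sum_{n\ge0,\ m\ge1}\frac{\sigma_2(\gcd(n,m))}m\,x^ny^m=\sum_{k\ge1}k\,\frac{\log(1-y^k)}{1-x^k}. \qedhere
\]
\end{proof}

\section{Proof of the correspondence}\label{s:proof}

\subsection{The local formula}
Let $Y\to B$ be a family, and let $\bt(z)$ take values in $H^*(Y)$. Insert $\bt$ at the marked points of $\Theta^\con$ and push forward to $\cZ_\con$. Denote the generating series of the resulting classes by $\Theta^\con(\bt)$. On $G$ we identify these classes with cohomology classes.

Weight the restriction to $R_m\cong S$ by $Q^m$. On nodal curves use variables $Q_1,Q_2$ for the two components, with $Q=Q_1Q_2$. Define $x,y,y_1,y_2$ as before, by restricting $\bt$ to the curve.

\begin{prop}\label{p:local}
On $N_{a,b}$, the class $\Theta^\con(\bt)$ is the coefficient of $Q_1^aQ_2^b$ in $\mathsf N(y_1,y_2)$. On $\coprod_mR_m$, modulo $H^{>2}(S)$, it equals
\begin{multline}\label{e:local}
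 -\sum_{n\ge1}\oint\operatorname{Li}_2\Bigl(\bigl(-\tfrac qz\bigr)^nQ\exp\pi_*\bigl(\bt-\tfrac n2K\bt'-\tfrac1{12}c_2\bt''\bigr)\Bigr)dz\\
 -\kappa\,\mathsf G(y)+\tfrac12\,\tilde\delta_*\mathsf N(y_1,y_2)_{\mathrm{diag}} .
\end{multline}
Here $\tilde\delta_*$ is the Gysin map, and the subscript selects the terms with equal powers of $Q_1$ and $Q_2$. The formula on $N_{a,b}$ is asserted for degree zero.
\end{prop}

\begin{proof}
\emph{Step 1.} Fix $m$, the power of $q$, and a set $I$ of marked points with their integers $k_i$. Over $R_m$, the space $\cZ^I_\con$ is the fibre power $\cC^I$. A Borel--Moore class on it is the same as a morphism
\[
 (\mathbf R\pi_*\QQ)^{\otimes I}\to\QQ_S[d],
\]
and in our case $d$ is even. Both $\Theta^\con$ and \eqref{e:local} are given by natural morphisms of this kind. Let $\mathsf D$ be their difference.

Let $\varepsilon_\delta$ be the sign local system of $\tilde\delta\to\delta$. The classes $1$, $K$ and $[C_1]-[C_2]$ give a natural isomorphism
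\begin{equation}\label{e:split}
 \QQ\oplus\QQ[-2]\oplus\varepsilon_\delta[-2]\xrightarrow{\ \sim\ }\mathbf R\pi_*\QQ ,
\end{equation}
as one checks on stalks. Write $(a_i,b_i,e_i)$ for the components of the $i$-th insertion under \eqref{e:split}.

The components of $\mathsf D$ are natural classes of even degree. They lie on $S$ if no factor $\varepsilon_\delta$ is involved, and on $\delta$ otherwise. By Lemma~\ref{l:char}, modulo $H^{>2}(S)$,
\[
 \mathsf D=P_0(a,b)+\kappa\,P_1(a,b)+\delta_*P_2(a,b,e).
\]
The $P_i$ are multilinear polynomials with rational coefficients, independent of the family. Only the degree zero parts of the arguments matter in $P_1$ and $P_2$. Similarly, on $N_{a,b}$ the difference of the two sides is a universal multilinear function of the restrictions of the insertions to the curve.

\step2 On $X_1$, all connected cycles of class $a\beta_1+b\beta_2$ are good. If $\theta$ has positive degree, then
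\begin{equation}\label{e:Li}
 -\operatorname{Li}_2(we^\theta)=-\operatorname{Li}_2(w)+\theta\log(1-w)-\frac{\theta^2}2\,\frac w{1-w}+\cdots .
\end{equation}
So Proposition~\ref{p:X1} says that, for even insertions, the difference has integral zero in each of these classes.

First take the class $m\beta_1$, and insertions in the span of $1$ and $h_1$. The degree zero parts of $(a_i,b_i)$ are then arbitrary. Multiply one insertion by $H$. This class is pulled back from a class of positive degree on $\Sigma_1$, so the effect is to multiply $\mathsf D$ by it. Hence $P_0=0$. If $I$ is empty there is nothing to multiply. In that case $P_0$ can occur only for $n=1$, and then the claim follows from the case of a single primary insertion, which acts as multiplication by a class pulled back from $\cZ$.

Without the factor $H$, the same insertions give $\kappa_1P_1=0$. Hence $P_1=0$.

Next take the class $m\beta_3$, and insertions in the span of $1,h_1,h_2$. The $64$ nodal fibres contribute equally, and the arguments of $P_2$ are arbitrary. Hence $P_2=0$.

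Finally, for $a\ne b$, the connected cycles of class $a\beta_1+b\beta_2$ are the $64$ cycles $aC_1+bC_2$. This proves the formula on $N_{a,b}$.

The polynomials $P_i$ have vanished identically, so the result also holds for odd insertions.
\end{proof}

\subsection{Counting good curves}
Fix $X$ and $\beta$, and take $Y,\rho,\vartheta$ from Theorem~\ref{t:red}. Pull all insertions back by $\rho$. For $m\beta'=\beta$, write $\int_{m,\beta'}$ for pairing with $\vartheta$ on the part of $R_m$ where the underlying curve has class $\beta'$.

For $a\beta_1+b\beta_2=\beta$, let $m^{a,b}_{\beta_1,\beta_2}$ be the $\vartheta$-count of ordered nodal curves with $[C_i]=\beta_i$, regarded as cycles $aC_1+bC_2$. When $a=b$ this is an integral over $\tilde\delta$, mapped to $R_a$. Let $[k]$ denote multiplication of cycles by $k$.

\begin{lem}\label{l:count}
For $\gamma\in H^4(X)$, $\gamma',\gamma''\in H^3(X)$ and $D\in H^2(X)$,
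\begin{gather*}
 \int_{m,\beta'}\pi_*\gamma=n_{0,\beta'}(\gamma),\qquad
 \int_{m,\beta'}\pi_*\gamma'\,\pi_*\gamma''=n_{0,\beta'}(\gamma',\gamma''),\\
 m^{a,b}_{\beta_1,\beta_2}=m_{\beta_1,\beta_2},\qquad
 \int_{m,\beta'}\pi_*(KD)=\psi_{\beta'}(D).
\end{gather*}
\end{lem}

\begin{proof}
\emph{Step 1.} Let $\Theta_1$ be the component of $\Theta^\con$ with $n=1$ and one marked point, with $k=0$. It has degree four. By Proposition~\ref{p:local}, it restricts to $[\cC]$ over $R_1$, and to zero over $R_m$ for $m>1$. Over $N_{a,b}$ and $E_m$ it vanishes for dimension reasons.

Insert $\gamma$, restrict to cycles of class $\beta'$, and push forward by $[m]$. This is a connected theory of degree zero. Its value on $X$ is $n_{0,\beta'}(\gamma)$, by Theorem~\ref{t:KT}. So Theorem~\ref{t:red} gives the first formula. The second is proved in the same way, with two marked points.

\step2 Take the product over $B$ of two copies of $\Theta_1$, restricted to the classes $\beta_1$ and $\beta_2$. Intersect it with the diagonal of $Y\times_BY$ at the marked points. The result is supported on pairs of cycles which meet. Pushing it forward by $(z_1,z_2)\mapsto az_1+bz_2$, we obtain a connected theory of degree zero. Its value on $X$ is $n_{0,\beta_1}\cdot n_{0,\beta_2}$.

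Over $G$, only pairs of good rational curves with good union contribute. By Lemmas \ref{l:good} and \ref{l:char}, the contributions are as follows:
\begin{itemize}
\item the pair $(C_1,C_2)$ of components of a nodal curve contributes $1$;
\item the pairs $(C_1,C_1+C_2)$ and $(C_1+C_2,C_2)$ contribute $-1$ each;
\item the pairs $(C,C)$ contribute the class $\pi_*c_2(\cN)=2[\delta]-\kappa$.
\end{itemize}
Theorem~\ref{t:red} and Step 1 give
\[
 n_{0,\beta_1}\cdot n_{0,\beta_2}=m^{a,b}_{\beta_1,\beta_2}-m^{a+b,b}_{\beta_1,\beta_2-\beta_1}-m^{a,a+b}_{\beta_1-\beta_2,\beta_2}\qquad(\beta_1\ne\beta_2),
\]
\[
 n_{0,\beta_1}\cdot n_{0,\beta_1}=m^{a,b}_{\beta_1,\beta_1}+\sum_{\beta'+\beta''=\beta_1}m^{a+b,a+b}_{\beta',\beta''}-n_{0,\beta_1}(c_2).
\]
This is the recursion \eqref{e:meet}. The third formula follows by induction on the degree of $\beta_1+\beta_2$.

\step3 Let $D$ have degree $d$ on a fibre of $\cC$, and degrees $d_1,d_2$ on the components of a nodal fibre. By \eqref{e:split},
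\[
 D=\pi^*D_0-\frac d2K+\frac{d_2-d_1}4\bigl([C_1]-[C_2]\bigr)
\]
for some $D_0\in H^2(S)$. Since $\pi_*K^2=-[\delta]$, it follows that
\[
 \pi_*(D^2)+d\,\pi_*(KD)=\delta_*(d_1d_2).
\]
Pair this with $\vartheta$, and use Steps 1 and 2. We find that the linear form $D\mapsto\int_{m,\beta'}\pi_*(KD)$ satisfies \eqref{e:psi}. In particular, $\psi_{\beta'}$ exists.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:con} and Theorem~\ref{t:red}, the coefficient of $Q^\beta$ in $\log Z(\bt)$ is the pairing of $\Theta^\con(\bt)|_G$ with $\vartheta$.

On the sets $R_m$ and $N_{a,b}$, use Proposition~\ref{p:local} and expand by \eqref{e:Li}. Since $\bt_1=0$, the part of positive degree in the exponent of \eqref{e:local} is
\[
 \pi_*\bt_3+\pi_*\bigl(\bt_4-\tfrac n2K\bt_2'-\tfrac{u'}{12}c_2\bigr)
\]
modulo $H^{>2}(S)$. By Lemma~\ref{l:count} and the symmetry of $\mathsf N$, these sets contribute exactly the terms $\mathsf R$, $\mathsf G$ and $\mathsf N$ of the theorem.

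It remains to treat the sets $E_m$. The degree zero part of $\Theta^\con(\bt)$ there is a locally constant function. By Lemma~\ref{l:char}(i), and since $\bt_1=0$, it is a universal expression in $q$, $\bt_0$ and $\int_E\bt_2$. Let $\nu(\beta')$ be the $\vartheta$-count of cycles $mE$ with $[E]=\beta'$, where $m\beta'=\beta$.

Let $\Theta_0$ be the component of $\Theta^\con$ with $n=0$ and no marked points. It vanishes on $R_m$ and $N_{a,b}$ by Proposition~\ref{p:local}. On $E_m$ it is a universal constant $\epsilon_m$. Apply Theorems \ref{t:red} and \ref{t:KT} to $[k]_*\Theta_0$, restricted to a class $\beta''$ with $k\beta''=\beta$. We get
\[
 \sum_{m\beta'=\beta''}\epsilon_m\,\nu(\beta')=\sum_{m\beta'=\beta''}\frac{\sigma_2(m)}m\,n_{1,\beta'} .
\]
Taking $X=X_2$ and $\beta=[E]$ shows that $\epsilon_1\ne0$. So this triangular system can be solved. There are universal constants $b_k$ such that
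\[
 \nu(\beta')=\sum_{k\beta''=\beta'}b_k\,n_{1,\beta''} .
\]

The total contribution of the sets $E_m$ to $\log Z(\bt)$ is therefore $\sum_\beta n_{1,\beta}\widetilde{\mathsf E}_\beta$. Here $\widetilde{\mathsf E}_\beta$ is a universal series in $q$, $Q^\beta$, $\bt_0$ and $\int_\beta\bt_2$.

Now apply what we have proved to $X_2$, in the classes $m[E]$. All other terms vanish, so $\log Z(\bt)=e\,\widetilde{\mathsf E}_{[E]}$. In Proposition~\ref{p:X2}, the series $\bt_0$ and $\int_E\bt_2$ are arbitrary. Hence $\widetilde{\mathsf E}_\beta=\mathsf E(y^\beta)$.
\end{proof}

\section{Tautological invariants}\label{s:taut}

\begin{proof}[Proof of Corollary~\ref{c:taut}]
Write $D=c_1(L)$. Since $P_n(X,\beta)$ has virtual dimension $n$, we may integrate the total Chern class
\[
 c(L^{[n]})=\exp\sum_{j\ge1}(-1)^{j-1}(j-1)!\,\ch_j(L^{[n]}).
\]
By Grothendieck--Riemann--Roch this is $e^{\tau(\bt)}$. Omitting the components of degree greater than four, we have
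\[
 u=\log(1+z),\qquad \bt_2=D\log(1+z),\qquad \bt_4=\frac{D^2/2+c_2/12}{1+z}.
\]
Thus $x=-q(1+1/z)$, and $y^\beta=Q^\beta$ for $L$-trivial $\beta$.

The series $\ell_n$ contain no positive powers of $z$, so all brackets $\pair{\cdot}{\cdot}$ vanish. For $N\ge1$ we have
\[
 \oint x^N\frac{dx}x=0,\qquad \oint\frac{dx}x=-1,\qquad \oint x^N\frac{dz}{1+z}=(-q)^N .
\]
Hence $\mathsf G=\mathsf N=0$ and $\mathsf E(Q^\beta)=\log M(Q^\beta)$.

Formula \eqref{e:psi} gives $n_{0,\beta}(D^2)=0$. Its polarisation, applied to $D$ and $\omega$, gives $\psi_\beta(D)=-2e_\beta$. Therefore
\[
 \mathsf R_\beta=e_\beta\sum_{n\ge1}n\log\bigl(1-(-q)^nQ^\beta\bigr).
\]
The product formula now follows from Theorem~\ref{t:main}.

Finally, suppose that $L$ has a section with smooth zero divisor $D$. The pullback of $L$ to a genus zero stable map of class $\beta$ is trivial. So $L$ descends to a line bundle on the moduli space of stable maps. Its induced section cuts out the stable maps to $D$, compatibly with virtual classes. By the divisor equation,
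\[
 \mathrm{GW}_{0,\beta}(\omega D)=(\omega\cdot\beta)\,\mathrm{GW}^D_{0,\beta}.
\]
The multiple cover formula of \S\ref{ss:gv} then gives $\mathrm{GW}^D_{0,\beta}=\sum_{k\beta'=\beta}k^{-3}e_{\beta'}$. This is the definition of the genus zero Gopakumar--Vafa invariants of $D$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} D.~Barlet and J.~Magn\'usson, \emph{Complex Analytic Cycles I}, Springer, 2019.
\bibitem{Bojko} A.~Bojko, \emph{Wall-crossing for zero-dimensional sheaves and Hilbert schemes of points on Calabi--Yau 4-folds}, arXiv:2102.01056.
\bibitem{BKLT} A.~Bojko, N.~Kuhn, H.~Liu and F.~Thimm, \emph{Wall-crossing for equivariant DT4 invariants}, arXiv:2608.23515.
\bibitem{BJ} D.~Borisov and D.~Joyce, \emph{Virtual fundamental classes for moduli spaces of sheaves on Calabi--Yau four-folds}, Geom. Topol. 21 (2017).
\bibitem{CMT} Y.~Cao, D.~Maulik and Y.~Toda, \emph{Stable pairs and Gopakumar--Vafa type invariants for Calabi--Yau 4-folds}, arXiv:1902.00003.
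\bibitem{CT1} Y.~Cao and Y.~Toda, \emph{Curve counting via stable objects in derived categories of Calabi--Yau 4-folds}, arXiv:1909.04897.
\bibitem{CT2} Y.~Cao and Y.~Toda, \emph{Gopakumar--Vafa type invariants on Calabi--Yau 4-folds via descendent insertions}, arXiv:2003.00787.
\bibitem{CT3} Y.~Cao and Y.~Toda, \emph{Tautological stable pair invariants of Calabi--Yau 4-folds}, arXiv:2009.03553.
\bibitem{Forst} F.~Forstneri\v c, \emph{Stein Manifolds and Holomorphic Mappings}, 2nd ed., Springer, 2017.
\bibitem{GJT} J.~Gross, D.~Joyce and Y.~Tanaka, \emph{Universal structures in $\C$-linear enumerative invariant theories}, SIGMA 18 (2022).
\bibitem{Joyce} D.~Joyce, \emph{Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694.
\bibitem{JU} D.~Joyce and M.~Upmeier, \emph{Bordism categories and orientations of moduli spaces}, arXiv:2503.20456.
\bibitem{K1} I.~Karpov, \emph{GW/PT-correspondence for CY 4-folds-I: Canonical Orientations}, arXiv:2610.02061.
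\bibitem{K2} I.~Karpov, \emph{GW/PT-correspondence for CY 4-fold-II: Virtual Classes}, arXiv:2611.03566.
\bibitem{KT} I.~Karpov and F.~Thimm, \emph{Universal Curve Counting in Calabi--Yau 4-folds}, arXiv:2611.02717.
\bibitem{KP} A.~Klemm and R.~Pandharipande, \emph{Enumerative geometry of Calabi--Yau 4-folds}, Comm. Math. Phys. 281 (2008).
\bibitem{MNOP2} D.~Maulik, N.~Nekrasov, A.~Okounkov and R.~Pandharipande, \emph{Gromov--Witten theory and Donaldson--Thomas theory, II}, Compos. Math. 142 (2006).
\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic Curves and Symplectic Topology}, 2nd ed., AMS, 2012.
\bibitem{OT} J.~Oh and R.~P.~Thomas, \emph{Counting sheaves on Calabi--Yau 4-folds, I}, Duke Math. J. 172 (2023).
\bibitem{OT2} J.~Oh and R.~P.~Thomas, \emph{Complex Kuranishi structures and counting sheaves on Calabi--Yau 4-folds, II}, arXiv:2305.16441.
\bibitem{PP} R.~Pandharipande and A.~Pixton, \emph{Gromov--Witten/Pairs descendent correspondence for toric 3-folds}, Geom. Topol. 18 (2014).
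\bibitem{Pardon} J.~Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.
\end{thebibliography}

\end{document}
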